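\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathcal F}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\pc}{^{\wedge}_{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{A stable characterization of $p$-local compact groups}
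\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the classifying spaces of $p$-local compact groups in
stable homotopy theory. A connected space has the mod $p$ homotopy type
of such a classifying space if and only if its $p$-completed suspension
spectrum splits off that of the classifying space of a compact Lie group,
by a projection that preserves the diagonal and a section that satisfies
Frobenius reciprocity. These conditions are imposed only up to homotopy,
and no map of spaces is assumed. For finite groups this is the description
proposed by Haynes Miller. In general it is a single homotopy-theoretic
definition covering finite groups, compact Lie groups, $p$-compact groups
and all exotic examples.

We deduce that each of these classifying spaces is determined, among all
$p$-complete spaces, by its suspension spectrum and the homotopy class of
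the diagonal. We also prove, for all primes and without the classification
of $p$-compact groups, that the homotopy fixed points of a Steinberg
automorphism of a connected $p$-compact group form a $p$-local finite group.
\end{abstract}

\maketitle

\section*{Introduction}

There are two established ways to do group theory at a prime $p$ without a
group. The $p$-compact groups of Dwyer--Wilkerson \cite{DW} have a very
short definition, in terms of a single space, but the only finite groups
among them are the $p$-groups. The $p$-local compact groups of
Broto--Levi--Oliver \cite{BLO3} include all finite groups, compact Lie
groups and $p$-compact groups, as well as the $p$-local finite groups of
\cite{BLO2}. Their definition is algebraic: a saturated fusion system over
a discrete $p$-toral group, together with a linking system. One would like
to describe this larger class, too, by a property of the classifying space.

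In the finite case Miller proposed such a property. The space should
receive a map from the classifying space of a finite $p$-group $S$, and
this map should have a stable section satisfying Frobenius reciprocity.
Ragnarsson \cite{R1} showed that $p$-local finite groups have this property,
and proved the converse for elementary abelian $S$. Ragnarsson--Stancu
\cite{RS} showed that Frobenius reciprocity in the double Burnside ring
implies saturation. They obtained the converse for dominant triples under
two further hypotheses on the spaces of maps from $BP$, for $P\le S$.

The subject of this paper is the general case, in which $S$ may have
positive rank. We show that retractive transfers characterize the
classifying spaces of all $p$-local compact groups (Theorem \ref{thm:main}).
The characterization is entirely stable. We do not assume that the space is
nilpotent, that its fundamental group is finite, or that any of the maps
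desuspends. The unstable map, the fusion system and the linking system are
all recovered from two stable maps and a few relations in the homotopy
category. Miller's statement is the case of rank zero.

In Section \ref{sec:segal} we show that the Segal conjecture, as a statement
about stable maps \emph{into} a space, passes from classifying spaces to
any space that is stably a retract of one. This lets us apply the transfer
to mapping spaces. We use it to prove saturation in Section
\ref{sec:fusion} and to identify the homotopy type in Section
\ref{sec:type}. The converse is in Section \ref{sec:converse}.

Section \ref{sec:appl} has three applications. First, classifying spaces of
$p$-local compact groups are closed under retracts, and under passage to
the base of a fibration whose fibre is finite with Euler characteristic
prime to $p$. Second, they are determined by their suspension spectra with
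diagonal. The suspension spectrum alone is not enough \cite{MP}; see
\cite{R2} for a related result comparing two finite groups. Third, twisted
fixed points of $p$-compact groups are $p$-local finite groups. This was
known in many cases, notably by work of Broto--M{\o}ller \cite{BM} and
Levi--Oliver \cite{LO}, but only by treating the groups one at a time
(see \cite[Section 1]{GL}).

Several ingredients are not ours. We rely on the Segal conjecture in the
form of May--Snaith--Zelewski \cite{MSZ}, on Lannes's theory \cite{Lan},
and on Gonz\'alez's finite approximations \cite{Gon}. Deducing saturation
from congruences between marks is the method of \cite{RS}. A criterion
reducing saturation to finite subgroups appears in \cite{BLO5}, although we
prove what we need directly. Stable transfers for $p$-local compact groups
were obtained from finite approximations in \cite{BCHV}, and Section
\ref{sec:converse} follows that idea. We do not settle the purely
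cohomological question raised in \cite[Section 3.1]{R1}.

\section{Background on $p$-local compact groups}

This section fixes notation and states the results we quote. The prime $p$
is fixed, and cohomology has coefficients in $\Fp$.

\subsection{Discrete $p$-toral groups}
A group $P$ is \emph{discrete $p$-toral} if it has a normal subgroup
$P_0\cong(\Z/p^\infty)^r$ of finite $p$-power index. Its \emph{order} is
$|P|=(r,|P/P_0|)$. Orders are well ordered lexicographically, and a proper
subgroup has smaller order. These groups are artinian, and each is the
union of an increasing sequence of finite subgroups. We write
$\Rep(P,S)=\Hom(P,S)/\Inn(S)$.

\begin{lemma}\label{lem:toral}
Let $P$ and $S$ be discrete $p$-toral groups.
\begin{itemize}
\item[(a)] If $P$ is finite, so is $\Rep(P,S)$. If $P$ is an increasing
union of subgroups $P_n$, then $\Rep(P,S)=\lim\Rep(P_n,S)$.
\item[(b)] $\Map(BP,BS\pc)\simeq\coprod_{\psi\in\Rep(P,S)}BC_S(\psi P)\pc$.
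\item[(c)] $BS\pc$ is a retract of $BK\pc$ for some $p$-toral compact Lie
group $K$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (b) and the first half of (a) are in \cite[Section 1]{BLO3}. In the
second half of (a), surjectivity follows by conjugating representatives
successively. Injectivity holds because the centralizers of the images of
the $P_n$ stabilize.

For (c), put $\pi=S/S_0$ and write $S_0=L\otimes\Z/p^\infty$ for a
$\Z_p\pi$-lattice $L$. Choose a lattice $L'$ such that $L\oplus L'$ is
rationally free. Then $L\oplus L'$ is the completion of a $\Z\pi$-lattice
$L_0$. The group $S$ is a retract of $(L'\otimes\Z/p^\infty)\rtimes S$.
Pushing this extension of $\pi$ out along
$L_0\otimes\Z/p^\infty\to L_0\otimes\mathbb R/\Z$ gives $K$.
\end{proof}

\subsection{Fusion systems and their classifying spaces}
A \emph{fusion system} $\F$ over $S$ is a category whose objects are the
subgroups of $S$ and whose morphisms are injective homomorphisms. It must
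contain the conjugations $c_s$ for $s\in S$, and each morphism must be an
isomorphism in $\F$ followed by an inclusion. A subgroup $P$ is
\begin{itemize}
\item \emph{fully centralized} if $|C_S(P)|$ is maximal in its
$\F$-conjugacy class;
\item \emph{fully automized} if $\Out_\F(P)$ is finite and has $\Out_S(P)$
as a Sylow $p$-subgroup;
\item \emph{receptive} if every $\F$-isomorphism $\alpha\colon P'\to P$
extends in $\F$ to
\[N_\alpha=\{x\in N_S(P')\mid \alpha c_x\alpha^{-1}\in\Aut_S(P)\};\]
\item \emph{centric} if $C_S(P')\le P'$ for every $\F$-conjugate $P'$ of $P$.
\end{itemize}
Receptive subgroups are fully centralized. The system is \emph{saturated} if
the following hold.
\begin{itemize}
\item[(S1)] Every subgroup is $\F$-conjugate to one that is fully automized
and receptive.
\item[(S2)] A homomorphism defined on an increasing union of subgroups is in
$\F$ if its restriction to each of them is.
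\end{itemize}
This is equivalent to the original definition by
\cite[Corollary 1.8]{BLO4}.

A saturated fusion system has a centric linking system $\mathcal L$, unique
up to isomorphism \cite{LL}, and $(S,\F,\mathcal L)$ is a \emph{$p$-local
compact group}. Its classifying space $B\F=|\mathcal L|\pc$ is $p$-complete
and comes with a map $\theta\colon BS\to B\F$. Let $\mathcal O^c(\F)$ be the
category of centric subgroups with morphism sets
$\Rep_\F(P,P')=\Hom_\F(P,P')/\Inn(P')$. We use these facts.
\begin{itemize}
\item[(F1)] For $\psi,\psi'\colon P\to S$, the maps $\theta B\psi$ and
$\theta B\psi'$ are homotopic if and only if $\psi'=\alpha\psi$ for a
morphism $\alpha$ of $\F$ \cite[Theorem 6.3]{BLO3}.
\item[(F2)] If $\widehat B$ is a functor from $\mathcal O^c(\F)$ to spaces
lifting the homotopy functor $P\mapsto BP\pc$, then
$\hocolim\widehat B$ is mod $p$ equivalent to $B\F$ under $BS$
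\cite[Propositions 4.6 and 5.9]{BLO3}.
\item[(F3)] The map $\theta^*$ is injective in cohomology. There are
saturated fusion systems $\F_i$ over finite subgroups
$S_1\le S_2\le\cdots$ with union $S$, such that
$B\F\simeq(\hocolim B\F_i)\pc$ compatibly with the maps from the $BS_i$
\cite{Gon}.
\end{itemize}

\subsection{Completions}
Spectra and smash products are $p$-completed throughout. We write $\Sp$ for
the sphere and $\Sp[X]$ for the completion of $\Sigma^\infty_+X$.

To avoid questions about completing mapping spaces we use $p$-profinite
spaces \cite{Mo,Lu}. A space is \emph{$p$-finite} if it has finitely many
components and finitely many nontrivial homotopy groups, all of them finite
$p$-groups. A \emph{tower} will mean a tower $Y=(Y_s)$ of $p$-finite spaces,
regarded as a pro-space. Put
\[H^*Y=\colim H^*Y_s,\qquad \Sp[Y]=\holim\Sp[Y_s].\]
A map of towers is an equivalence if and only if it is a cohomology
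isomorphism, and also if and only if it is an equivalence on homotopy
limits.

We say that $Y$ has \emph{finite type} if each $H^nY$ is finite. Then
$\Sp[Y]$ is connective, has cohomology $H^*Y$, and has
$\pi_0\Sp[Y]=\Z_p[\pi_0Y]$. On towers of finite type, $\Sp[-]$ takes
products to smash products.

A space $X$ of finite type is identified with its Postnikov-truncated
Bousfield--Kan tower \cite{BK}. This has the same cohomology and the same
$\Sp[X]$, and its homotopy limit is $X\pc$. Maps into $X$ will mean maps
into $X\pc$. For a finite $p$-group $Q$ we write $X^Q$ for the tower
$\Map(BQ,X_s)$, so that $\pi_0X^Q=[BQ,X]$. The homotopy groups of all the
mapping spaces and mapping spectra from $BQ$ are profinite, so $\lim^1$
terms vanish. In particular, if $P$ is an increasing union of finite
$p$-groups $P_n$, then
\begin{equation}\label{eq:limit}
[BP,X]=\lim\,[BP_n,X],\qquad
[\Sp[BP],\Sp[X]]=\lim\,[\Sp[BP_n],\Sp[X]].
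\end{equation}

If a group $C$ of order $p$ acts on a tower $Y$, we form $Y_{hC}$ and
$Y^{hC}$ levelwise. Let $\Fix$ be the left adjoint of the functor
$M\mapsto H^*BC\otimes M$, from unstable modules to unstable
$H^*BC$-modules. Lannes's theorem \cite[Section 4]{Lan}, \cite{Mo} says that
the evaluation map $H^*Y_{hC}\to H^*BC\otimes H^*Y^{hC}$ is adjoint to an
isomorphism
\begin{equation}\label{eq:fix}
\Fix H^*Y_{hC}\cong H^*Y^{hC}.
\end{equation}

\section{Retractive transfers}

Here we give the stable form of the definition in \cite{R1} and state the
main theorem. Equations between stable maps are always meant up to homotopy.
The diagonal of a space and its projection to a point are denoted by
$\Delta$ and $\epsilon$.

\begin{definition}
A map $\phi\colon\Sp[Y]\to\Sp[X]$ is a \emph{coalgebra map} if
$\Delta\phi=(\phi\wedge\phi)\Delta$ and $\epsilon\phi=\epsilon$. A map
$t\colon\Sp[X]\to\Sp[Y]$ satisfies \emph{Frobenius reciprocity} for $\phi$ if
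\begin{equation}\label{eq:frob}
(1\wedge t)\,\Delta=(\phi\wedge1)\,\Delta\,t.
\end{equation}
If also $\phi t=\id$, then $t$ is a \emph{retractive transfer} for $\phi$.
We say that $Y$ \emph{dominates} $X$ if such a pair $(\phi,t)$ exists.
\end{definition}

Composing the pairs shows that domination is transitive. For connected $X$,
the \emph{degree} of $t$ is the element of $\Z_p$ that $\epsilon t$ induces
on $\pi_0$.

\begin{lemma}\label{lem:examples}
Let $X$ be connected. Then $Y$ dominates $X$ in each of these cases.
\begin{itemize}
\item[(a)] There are a coalgebra map $\phi$ and a map $t$ of unit degree
satisfying \eqref{eq:frob}.
\item[(b)] $X$ is a homotopy retract of $Y$.
\item[(c)] There is a fibration $F\to Y\to X$ with $H^*F$ finite and
$\chi(F)$ prime to $p$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Applying $1\wedge\epsilon$ to \eqref{eq:frob} gives
$\phi t=(1\wedge\epsilon t)\Delta$. Call this map $u$. It acts on homology as
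multiplication by the degree, so it is an equivalence. It satisfies
$(1\wedge u)\Delta=\Delta u$, and hence so does $u^{-1}$. Therefore $tu^{-1}$
is a retractive transfer.

(b) Let $\phi$ be induced by the retraction and $t$ by the inclusion.

(c) Any natural family of maps $\Sp\to\Sp[F_x]$ into the fibres over the
points $x\in X$ has a colimit $t\colon\Sp[X]\to\Sp[Y]$ satisfying
\eqref{eq:frob}. The Becker--Gottlieb transfer, in the form of \cite{Dw},
comes from such a family and has degree $\chi(F)$. Now use (a).
\end{proof}

\begin{theorem}\label{thm:main}
For a connected space $X$ the following are equivalent.
\begin{itemize}
\item[(i)] $X$ is $p$-good, and $X\pc$ is the classifying space of a
$p$-local compact group.
\item[(ii)] $X$ is dominated by $BS$ for a discrete $p$-toral group $S$.
\item[(iii)] $X$ is dominated by $BK$ for a compact Lie group $K$.
\end{itemize}
Moreover, suppose that $\phi\colon\Sp[BS]\to\Sp[X]$ is a coalgebra map with a
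retractive transfer. Then there are a quotient $\bar S$ of $S$, a saturated
fusion system $\F$ over $\bar S$, and an equivalence $B\F\simeq X\pc$ under
which $\phi$ is induced by $BS\to B\bar S\to B\F$.
\end{theorem}
\begin{proof}
We indicate where each step is carried out. Condition (ii) implies (iii) by
Lemmas \ref{lem:toral}(c) and \ref{lem:examples}(b). A compact Lie group $K$
has a $p$-toral subgroup $N$ with $\chi(K/N)$ prime to $p$, and $BN$ is mod
$p$ equivalent to the classifying space of a discrete $p$-toral group. So
(iii) implies (ii) by Lemma \ref{lem:examples}(c). Proposition
\ref{prop:converse} shows that (i) implies (ii).

Now suppose given $(\phi,t)$. Then $X$ has finite type, and by Theorem
\ref{thm:desusp} the map $\phi$ is induced by some $f\colon BS\to X$. By Lemma
\ref{lem:kernel} we may divide $S$ by the kernel of $f$. The fusion system
$\F$ defined by $f$ is then saturated by Proposition \ref{prop:sat}, and
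Proposition \ref{prop:type} gives the equivalence $B\F\simeq X\pc$.
\end{proof}

\section{Stable maps into split spaces}\label{sec:segal}

Call a space $X$ \emph{split} if $\Sp[X]$ is a retract of $\Sp[BS]$ for some
discrete $p$-toral group $S$. By Lemma \ref{lem:toral}(c) it is then a
retract of $\Sp[BK]$ for a $p$-toral Lie group $K$. Products of split spaces
are split. In this section we show that stable maps between split spaces act
on their mapping spaces, and we compute the stable maps from $BQ$ into a
split space.

\subsection{Fixed points and the Tate construction}
Let $C$ be a group of order $p$ acting on a tower $Y$. There is a natural map
\[\sigma_Y\colon\Sp[Y^{hC}]\longrightarrow\Sp[Y]^{hC}
\longrightarrow\Sp[Y]^{tC}\]
to the Tate construction. Equivariant maps of spectra are understood in the
Borel sense.

\begin{lemma}\label{lem:retract}
Let $C$ act on towers $Y$ and $Z$ of finite type, and let $\Sp[Y]$ be an
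equivariant retract of $\Sp[Z]$. If $Z^{hC}$ has finite type and $\sigma_Z$ is
an equivalence, then the same holds for $Y$.
\end{lemma}
\begin{proof}
Let $i\colon\Sp[Y]\to\Sp[Z]$ and $r\colon\Sp[Z]\to\Sp[Y]$ be equivariant maps
with $ri=\id$. Equivariant stable maps induce maps of unstable
$H^*BC$-modules on Borel cohomology. By \eqref{eq:fix}, $H^*Y^{hC}$ is
therefore a retract of $H^*Z^{hC}$, and has finite type.

For an equivariant map $h\colon\Sp[Y]\to\Sp[Z]$ put
$\bar h=\sigma_Z^{-1}h^{tC}\sigma_Y$. We claim that
\begin{equation}\label{eq:key}
\bar h^*=\Fix(h^*)\colon H^*Z^{hC}\longrightarrow H^*Y^{hC}.
\end{equation}
Let $j_Y\colon\Sp[Y^{hC}]\to\Sp[Y]^{hC}$ and $j_Z$ be the canonical maps. The
difference $h^{hC}j_Y-j_Z\bar h$ vanishes in $\Sp[Z]^{tC}$, so it factors
through the norm $\Sp[Z]_{hC}\to\Sp[Z]^{hC}$. A class $x\in H^nZ_{hC}$ is an
equivariant map $\Sp[Z]\to\Sigma^nH\Fp$. The norm of $H\Fp$ is null, being a
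map of $H\Fp$-modules that is zero on homotopy groups. Hence
\[j_Y^*h^*x=(1\otimes\bar h^*)j_Z^*x\quad\text{in } H^*BC\otimes H^*Y^{hC}.\]
Now \eqref{eq:key} follows from the adjunction that defines $\Fix$.

The spectrum $\Sp[Y]^{tC}$ is a retract of $\Sp[Z^{hC}]$, and so is connective.
Its inclusion is $\iota=\sigma_Z^{-1}i^{tC}$, and the corresponding idempotent
is $\overline{ir}$. Apply \eqref{eq:key} to $ir$, with $Z$ in the role of $Y$.
It shows that the surjection $\iota^*$ has kernel
$\ker\Fix((ir)^*)=\ker\Fix(i^*)$. Applied to $i$, it shows that
$\sigma_Y^*\iota^*=\Fix(i^*)$, which is surjective. Thus $\sigma_Y^*$ is an
isomorphism. A cohomology isomorphism of connective $p$-complete spectra is
an equivalence.
\end{proof}

We need the following form of the Segal conjecture \cite{MSZ}. Let $Q$ be a
finite $p$-group, let $K$ be a compact Lie group, and let $B$ be the
classifying $Q$-space for equivariant principal $K$-bundles. Then the genuine
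$Q$-spectrum $E=\Sigma^\infty_QB_+$ is \emph{complete}, meaning that
$E^R\to E^{hR}$ is a $p$-adic equivalence for all $R\le Q$. In particular, by
the tom Dieck splitting, $[\Sp[BQ],\Sp[BK]]$ is generated over $\Z_p$ by the
maps $\Sp[B\psi]\tr_R^Q$. Here $R\le Q$, $\psi\colon R\to K$ is a homomorphism,
and $\tr_R^Q\colon\Sp[BQ]\to\Sp[BR]$ is the transfer.

\begin{theorem}\label{thm:fixed}
Let $Q$ be a finite $p$-group. If $X$ is split, then $X^Q$ has finite type. To
each map $h\colon\Sp[X]\to\Sp[X']$, with $X$ and $X'$ split, one can assign a
map $h^Q\colon\Sp[X^Q]\to\Sp[X'^{\,Q}]$. This assignment is $\Z_p$-linear and
preserves composites and smash products. It extends the functor $X\mapsto X^Q$
on maps of spaces.
\end{theorem}
\begin{proof}
Choose a central series $1=Q_0<Q_1<\dots<Q_n=Q$ whose quotients
$C_j=Q_{j+1}/Q_j$ have order $p$. Put $X_j=X^{Q_j}$. This tower has an action
of $Q/Q_j$, and $X_{j+1}=X_j^{hC_j}$. We show that all the $X_j$ have finite
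type and that the maps
\begin{equation}\label{eq:step}
\sigma\colon\Sp[X_{j+1}]\longrightarrow\Sp[X_j]^{tC_j}
\end{equation}
are equivalences. They are equivariant for $Q/Q_{j+1}$.

First let $X=Z=BK$, with $K$ a $p$-toral Lie group, and take $B$ and $E$ as
above. We have $B^{Q_j}\simeq\coprod_\psi BC_K(\psi Q_j)$, and the map
$B^{Q_j}\to Z_j$ induces an equivalence of towers by \cite{DZ}. The
$Q/Q_j$-spectrum $E^{Q_j}$ is complete. The geometric fixed point spectrum
$\Sigma^\infty_{Q/Q_j}B^{Q_j}_+$ is a retract of it, and so is complete as well.
Completeness for the subgroup $C_j$ says that \eqref{eq:step} is an
equivalence.

In general $\Sp[X]$ is a retract of such an $\Sp[Z]$. Suppose inductively that
$\Sp[X_j]$ is a $Q/Q_j$-equivariant retract of $\Sp[Z_j]$. By Lemma
\ref{lem:retract}, $X_{j+1}$ has finite type and \eqref{eq:step} is an
equivalence. Applying $(-)^{tC_j}$ to the retraction completes the inductive
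step.

So $\Sp[X^Q]$ is naturally equivalent to $\Phi\Sp[X]$, where $\Phi$ is the
composite of the functors $(-)^{tC_j}$. Define $h^Q=\Phi h$. The functor $\Phi$
is exact and lax symmetric monoidal \cite[Section I.3]{NS}, and the maps
$\sigma$ are compatible with products. Since products of split spaces are
split, the stated properties follow.
\end{proof}

\begin{corollary}\label{cor:components}
Let $f\colon Y\to X$ be a map of split spaces, and let $t$ satisfy Frobenius
reciprocity for $\Sp[f]$. Then $t^Q$ maps the summand belonging to a component
of $X^Q$ into the summand belonging to its preimage in $Y^Q$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:fixed}, $t^Q$ satisfies \eqref{eq:frob} for $f^Q$. Compose
this relation with $e\wedge1$, where $e\colon\Sp[X^Q]\to\Sp$ is the
characteristic function of the component.
\end{proof}

The transfer $\tr_R^Q$ satisfies Frobenius reciprocity. If $R<Q$, the identity
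of $BQ$ does not lift to $BR$. Hence
\begin{equation}\label{eq:vanish}
(\tr_R^Q)^Q\text{ is null on the identity component $BZ(Q)$ of $(BQ)^Q$,
for }R<Q.
\end{equation}

\subsection{Marks}
Let $X$ be split, and put $A(Q,X)=[\Sp[BQ],\Sp[X]]$. For $R\le Q$ and
$g\in[BR,X]$ we write $[R,g]=\Sp[g]\tr_R^Q\in A(Q,X)$. The \emph{mark} of
$h\in A(Q,X)$ is the image
\[\mu(h)\in\pi_0\Sp[X^Q]=\Z_p\bigl[[BQ,X]\bigr]\]
of the identity of $BQ$ under $h^Q$. We write $\mu(h)_g$ for the coefficient of
$g$ in it.

\begin{proposition}\label{prop:marks}
Let $X$ be split and let $Q$ be a finite $p$-group.
\begin{itemize}
\item[(a)] The $[R,g]$ generate $A(Q,X)$ over $\Z_p$. We have $\mu[Q,g]=g$,
and $\mu[R,g]=0$ for $R<Q$. In particular $\mu$ is natural for isomorphisms
of $Q$.
\item[(b)] Let $\mathcal C$ be a set of pairs $(R,g)$, possibly empty, closed
under $Q$-conjugation and restriction. Suppose that $\mu(h|_R)_g=0$ for all
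$(R,g)\notin\mathcal C$. Then $h$ is a linear combination of the $[R,g]$ with
$(R,g)\in\mathcal C$.
\item[(c)] If $R\trianglelefteq Q$ and $\gamma\in[BR,X]$ is fixed by $Q$, then
\[\mu(h|_R)_\gamma\equiv\sum_{g|_{BR}=\gamma}\mu(h)_g\pmod p .\]
\end{itemize}
\end{proposition}
\begin{proof}
(a) The values of $\mu$ follow from Theorem \ref{thm:fixed} and
\eqref{eq:vanish}. For $X=BK$, the Segal conjecture now shows that the kernel
of $\mu$ is the sum of the subgroups $A(R,X)\tr_R^Q$ with $R<Q$. Both the kernel
and this sum are natural in stable maps, so they also agree for retracts.
Generation follows by induction on $|Q|$.

For the other two parts, the double coset formula gives, for $R'\le Q$,
\begin{equation}\label{eq:dc}
\mu\bigl([R,g]|_{R'}\bigr)=\sum_{Rx\,:\ xR'x^{-1}\le R}g\circ Bc_x .
\end{equation}

(b) Write $h$ as a combination of pairwise nonconjugate pairs. Suppose that a
pair $(R,g)\notin\mathcal C$ has nonzero coefficient, and choose it with $|R|$
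maximal. By \eqref{eq:dc}, $\mu(h|_R)_g$ is a positive integer multiple of that
coefficient. This is a contradiction.

(c) It suffices to take $h=[R_1,g]$. For $R_1=Q$ the two sides agree. For
$R_1<Q$ the right side is zero. By \eqref{eq:dc} the left side is then $0$ or
$[Q:R_1]$, because $\gamma$ is fixed.
\end{proof}

\begin{theorem}\label{thm:desusp}
Let $X$ be split and let $P$ be discrete $p$-toral. Then $g\mapsto\Sp[g]$ is a
bijection from $[BP,X]$ to the set of homotopy classes of coalgebra maps
$\Sp[BP]\to\Sp[X]$.
\end{theorem}
\begin{proof}
By \eqref{eq:limit} we may assume that $P$ is finite. The map is injective since
$\mu(\Sp[g])=g$. Let $h$ be a coalgebra map. Then so is $h^P$. Hence $\mu(h)$ is
a grouplike element of $\Z_p[[BP,X]]$, that is, a single class $g$.

For $R\trianglelefteq P$ we likewise have $\mu(h|_R)=\gamma$ for a single class
$\gamma$, and this class is fixed by $P$. Proposition \ref{prop:marks}(c) forces
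$\gamma=g|_{BR}$. All subgroups of $P$ are subnormal, so the same holds for
every $R\le P$. Thus all restrictions of $h-\Sp[g]$ have zero mark. By
Proposition \ref{prop:marks}(b), with $\mathcal C$ empty, $h=\Sp[g]$.
\end{proof}

\section{The fusion system of a retractive transfer}\label{sec:fusion}

In this section and the next, $X$ is connected, $S$ is discrete $p$-toral, and
$f\colon BS\to X$ is a map for which $\Sp[f]$ has a retractive transfer $t$. In
particular $X$ is split. We first remove the kernel of $f$, and then prove that
its fusion system is saturated.

\subsection{The kernel}
Call a subgroup $A\le S$ \emph{null} if $f|_{BA}$ is null-homotopic.

\begin{lemma}\label{lem:kernel}
The map $f$ factors through a map $\bar f\colon B\bar S\to X$, for a quotient
$\bar S$ of $S$, such that $\bar f$ has a retractive transfer and no nontrivial
null subgroup.
\end{lemma}
\begin{proof}
The ring $H^*BS$ is Noetherian \cite{DW}, and $t^*$ is an $H^*X$-linear
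retraction onto $H^*X$. So $H^*X$ is Noetherian. By \cite{DWnull} and
\eqref{eq:fix}, $X\pc$ is then equivalent to the null component of
$\Map(BA,X\pc)$ when $A$ has order $p$.

Whenever this holds for a normal subgroup $A$ of a group $P$, the Zabrodsky
lemma identifies $\Map(B(P/A),X\pc)$ with the space of maps from $BP$ that are
null on $BA$. By induction and passage to the limit, it therefore holds for
all discrete $p$-toral groups $A$.

It follows that if $A$ and $A'$ are null and $A'$ normalizes $A$, then $AA'$ is
null. Indeed $f|_{B(AA')}$ factors through the classifying space of
$AA'/A\cong A'/(A\cap A')$, and the resulting map is null because it is null on
$BA'$.

Let $A$ be a maximal null subgroup of a finite subgroup $Q\le S$. Then $A$
contains every null subgroup of $N_Q(A)$. So $N_Q(A)$ is self-normalizing, and
hence equal to $Q$. Thus $A$ contains every null subgroup of $Q$. By
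\eqref{eq:limit}, $S$ has a largest null subgroup. It is normal, and we let
$\bar S$ be the quotient. The composite of $t$ with $\Sp[BS]\to\Sp[B\bar S]$ is a
retractive transfer for $\bar f$.
\end{proof}

From now on we assume that $f$ has no nontrivial null subgroup. Define
\[\Hom_\F(P,P')=\{\psi\in\Hom(P,P')\mid f\circ B\psi\simeq f|_{BP}\}.\]
These homomorphisms are injective and form a fusion system $\F$ over $S$.
Condition (S2) holds by \eqref{eq:limit}. Together with Lemma
\ref{lem:toral}(a), this gives a compactness principle. Suppose that $P$ is an
increasing union of finite subgroups $P_n$, and that nonempty subsets
$D_n\subseteq\Rep_\F(P_n,S)$ restrict into one another. Then some
$\psi\in\Hom_\F(P,S)$ restricts into every $D_n$.

\subsection{Finite subgroups}
For a finite subgroup $Q\le S$ and $\psi\in\Rep(Q,S)=[BQ,BS]$, put
\[m_Q(\psi)=\mu\bigl(t\circ\Sp[f|_{BQ}]\bigr)_\psi\in\Z_p .\]
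These numbers have three properties.
\begin{itemize}
\item[(M1)] If $m_Q(\psi)\ne0$, then $\psi$ is in $\F$.
\item[(M2)] $\sum_\psi m_Q(\psi)=1$.
\item[(M3)] If $\alpha\colon Q'\to Q$ is an $\F$-isomorphism, then
$m_{Q'}(\psi\alpha)=m_Q(\psi)$.
\end{itemize}
The first is Corollary \ref{cor:components}. The second follows from
$\Sp[f]t=\id$, and the third from $f\circ B\alpha\simeq f|_{BQ'}$.

\begin{lemma}\label{lem:finite}
Let $Q\le S$ be finite.
\begin{itemize}
\item[(a)] If $m_Q(\psi)$ is a unit, then $\psi Q$ is receptive.
\item[(b)] Every $p$-subgroup $\Gamma\le\Aut_\F(Q)$ fixes a class
$\psi\in\Rep_\F(Q,S)$ for which $\psi Q$ is receptive. In particular, $Q$ is
$\F$-conjugate to a subgroup that is fully automized and receptive.
\item[(c)] If $Q$ is fully centralized, then it is receptive.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $\alpha\colon Q'\to\psi Q$ be an $\F$-isomorphism. By (M3),
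$m_{Q'}(\alpha)$ is a unit. Let $N$ be finite with $Q'\le N\le N_\alpha$. Then $N$
fixes the class of $\alpha$ in $\Rep(Q',S)$. By Proposition \ref{prop:marks}(c),
this class extends to some $\chi\in\Rep(N,S)$ with $m_N(\chi)\ne0$, and $\chi$ is
in $\F$ by (M1). By compactness $\alpha$ extends in $\F$ to $N_\alpha$.

(b) By (M2) and (M3), $\Gamma$ fixes a class $\psi$ with $m_Q(\psi)$ a unit. Now
use (a). To say that $\psi$ is fixed means that
$\psi\Gamma\psi^{-1}\le\Aut_S(\psi Q)$. The last claim follows by taking $\Gamma$
to be a Sylow subgroup.

(c) Let $Q^*$ be a fully automized and receptive conjugate of $Q$. By Sylow's
theorem there is an $\F$-isomorphism $Q\to Q^*$ carrying $\Aut_S(Q)$ into
$\Aut_S(Q^*)$. It extends to a morphism $\chi$ defined on $N_S(Q)$. Since $Q$ is
fully centralized, $\chi(C_S(Q))=C_S(Q^*)$.

Let $\alpha\colon Q'\to Q$ be an $\F$-isomorphism. Then $\chi\alpha$ extends to
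$N_\alpha$. The image of the extension lies in
$\chi(N_S(Q))C_S(Q^*)=\chi(N_S(Q))$. Composing with $\chi^{-1}$ gives an extension
of $\alpha$.
\end{proof}

\subsection{Infinite subgroups}

\begin{lemma}\label{lem:out}
The group $\Out_\F(P)$ is finite for every $P\le S$.
\end{lemma}
\begin{proof}
Let $r$ be the rank of $S$, and let $A\le S$ be finite abelian. The group
$\Aut_{S_0}(A)$ acts trivially on $A\cap S_0$ and on $A/(A\cap S_0)$. It therefore
embeds in $\Hom(A/(A\cap S_0),S_0)$, and so $|\Aut_S(A)|\le|S/S_0|^{r+1}$.

Let $U_n$ be the $p^n$-torsion subgroup of $P_0$. By Lemma \ref{lem:finite}(b),
the $p$-part of $|\Aut_\F(U_n)|$ obeys the same bound. Its prime-to-$p$ part
divides $|GL_r(\Fp)|$. These orders are thus bounded independently of $n$, and
hence $\Aut_\F(P_0)$ is finite.

So a subgroup of finite index in $\Aut_\F(P)$ acts trivially on $P_0$ and on
$P/P_0$. Modulo conjugation by $P_0$, it embeds in the finite group
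$H^1(P/P_0;P_0)$.
\end{proof}

\begin{proposition}\label{prop:sat}
The fusion system $\F$ is saturated. Moreover, each $P\le S$ is $\F$-conjugate
to a subgroup all of whose sufficiently large finite subgroups are receptive.
\end{proposition}
\begin{proof}
Let $\Gamma\le\Aut_\F(P)$ be the preimage of a Sylow $p$-subgroup of $\Out_\F(P)$.
It is a locally finite $p$-group, so $\Gamma=\Gamma_1\Inn(P)$ for a finite
$p$-subgroup $\Gamma_1$. Write $P$ as an increasing union of finite
$\Gamma_1$-invariant subgroups $P_n$.

Let $c_n$ be the largest order of the centralizer of an $\F$-conjugate of $P_n$.
The sequence $c_n$ is nonincreasing. After discarding some terms we may assume
that it is constant, with value $c$. Let $D_n$ be the set of $\Gamma_1$-fixed
classes $\psi\in\Rep_\F(P_n,S)$ with $|C_S(\psi P_n)|=c$. It is nonempty by Lemma
\ref{lem:finite}(b), and restriction maps $D_{n+1}$ into $D_n$. Compactness gives
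$\psi\in\Hom_\F(P,S)$ restricting into every $D_n$.

Put $P^*=\psi P$. By Lemma \ref{lem:toral}(a) the class of $\psi$ is fixed by
$\Gamma_1$, so $P^*$ is fully automized. Let $Q$ be finite with
$\psi P_1\le Q\le P^*$. Its centralizer has order at least $c$, and no conjugate
of $Q$ has a larger one. So $Q$ is fully centralized, and it is receptive by
Lemma \ref{lem:finite}(c).

It remains to show that $P^*$ is receptive. Let $\alpha\colon P'\to P^*$ be an
$\F$-isomorphism. Write $N_\alpha$ as an increasing union of finite subgroups
$N_k$, and put $Q_k=N_k\cap P'$. Then $N_k\le N_{\alpha|Q_k}$, and $\alpha Q_k$ is
receptive for large $k$. So the set of classes in $\Rep_\F(N_k,S)$ extending the
class of $\alpha|_{Q_k}$ is nonempty. Compactness gives a morphism on $N_\alpha$
that agrees with $\alpha$ on each $Q_k$ up to conjugation. By Lemma
\ref{lem:toral}(a) it agrees with $\alpha$ on $P'$ up to conjugation. This proves
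(S1).
\end{proof}

\section{The homotopy type of a dominated space}\label{sec:type}

We keep the notation of the previous section, and compare $X$ with $B\F$. The
first step is to compute the mapping spaces of centric subgroups.

\begin{proposition}\label{prop:centric}
If $P\le S$ is centric, then multiplication $Z(P)\times P\to S$ induces an
equivalence $BZ(P)\pc\simeq\Map(BP,X\pc)_{f}$.
\end{proposition}
\begin{proof}
Put $Z=Z(P)$. We may replace $P$ by the conjugate given in Proposition
\ref{prop:sat}. Then every sufficiently large finite subgroup $Q\le P$ is
receptive, has $C_S(Q)=Z$, and is such that $H^*BZ\to H^*B(Z\cap Q)$ is injective.
Note that $Z\cap Q=Z(Q)$. We show that $\iota\colon BZ\to X^Q_f$ is a cohomology
isomorphism for each such $Q$. The result then follows by taking the homotopy
limit over $Q$.

The map $t^Q$ is a section of $\Sp[f^Q]$. By Lemma \ref{lem:toral}(b), $H^*X^Q_f$
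therefore injects into the product of the $H^*BC_S(\psi Q)$, for
$\psi\in\Rep_\F(Q,S)$. Since $Q$ is receptive, each $\psi^{-1}$ extends in $\F$ to
a morphism carrying $C_S(\psi Q)$ into $Z$. So each map $BC_S(\psi Q)\to X^Q_f$
factors through $\iota$ up to homotopy. Hence $\iota^*$ is injective.

By (M2), choose $\psi$ with $m_Q(\psi)$ a unit. Both $Q$ and $\psi Q$ are receptive,
so $\psi$ extends to $QZ$ and maps $Z$ isomorphically onto $C_S(\psi Q)$. Given
$x\in H^*BZ$, let $x'\in H^*(BS)^Q$ be the class that corresponds to $x$ on the
component of $\psi$ and is zero on the other components. Put $y=(t^Q)^*x'$.

By Proposition \ref{prop:marks}(a), $t\circ\Sp[f|_{BQ}]$ is the sum of
$\sum_\chi m_Q(\chi)\Sp[B\chi]$ and of maps that factor through transfers to proper
subgroups of $Q$. Apply $(-)^Q$ and restrict to the identity component $BZ(Q)$. By
\eqref{eq:vanish} the latter maps contribute nothing. We conclude that $\iota^*y$
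and $m_Q(\psi)x$ have the same restriction to $BZ(Q)$. They are therefore equal,
and $\iota^*$ is surjective.
\end{proof}

\begin{proposition}\label{prop:type}
The space $X$ is $p$-good, and there is an equivalence $h\colon B\F\to X\pc$ with
$h\theta\simeq f$.
\end{proposition}
\begin{proof}
Consider the $\infty$-category of spaces over $X\pc$, and its full subcategory on
the objects $BP\pc\to X\pc$ with $P$ centric. The space of morphisms from $P$ to
$P'$ is the fibre over $f|_{BP}$ of
\[\Map(BP,BP'{}\pc)\longrightarrow\Map(BP,X\pc).\]
By Lemma \ref{lem:toral}(b), the components lying over that of $f|_{BP}$ are indexed
by $\Rep_\F(P,P')$, and each is equivalent to $BZ(P)\pc$. By Proposition
\ref{prop:centric} each maps by an equivalence. So the fibre is the discrete set
$\Rep_\F(P,P')$, and the subcategory is equivalent to $\mathcal O^c(\F)$.

We thus obtain a functor $\widehat B$ as in (F2), together with a map
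$\hocolim\widehat B\to X\pc$. Since $X\pc$ is $H\Fp$-local, this gives a map
$h\colon B\F\to X\pc$ with $h\theta\simeq f$.

The map $h^*\colon H^*X\to H^*B\F$ is injective because $f^*$ is. To see that it is
surjective, let $y\in H^*B\F$, and put $x=\theta^*y$ and $\omega=t\circ\Sp[f]$. Let
$Q\le S$ be finite. By (M1) and Proposition \ref{prop:marks}(b) we can write
\[\omega|_{BQ}=\sum_i a_i[R_i,B\psi_i],\qquad \psi_i\in\Hom_\F(R_i,S).\]
Since $\omega$ has degree one, $\sum a_i[Q:R_i]=1$. By (F1),
$\psi_i^*x=x|_{BR_i}$. Hence
\[(\omega^*x)|_{BQ}=\sum_ia_i[Q:R_i]\,x|_{BQ}=x|_{BQ}.\]
This holds for all $Q$, so $x=\omega^*x=\theta^*h^*(t^*x)$. As $\theta^*$ is injective
by (F3), we get $y=h^*(t^*x)$.

Thus $h$ is an equivalence of towers, and so of their homotopy limits. It follows
also that $X\to X\pc$ is a cohomology isomorphism.
\end{proof}

\section{$p$-local compact groups have retractive transfers}\label{sec:converse}

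We now prove the remaining implication of Theorem \ref{thm:main}. It follows from
the finite case by compactness; compare \cite{BCHV}.

\begin{proposition}\label{prop:converse}
If $\F$ is a saturated fusion system over a discrete $p$-toral group $S$, then
$\Sp[\theta]\colon\Sp[BS]\to\Sp[B\F]$ has a retractive transfer.
\end{proposition}
\begin{proof}
Take $\F_i$ as in (F3), with maps $\iota_i\colon B\F_i\to B\F$. All the spaces involved
have finite type. So the groups of stable maps between them, and into their
products, are profinite, and composition and smash product are continuous. Let $T_i$
be the set of those $t\in[\Sp[B\F_i],\Sp[BS]]$ that satisfy
\[\Sp[\theta]\,t=\Sp[\iota_i],\qquad
(\Sp[\iota_i]\wedge t)\Delta=(\Sp[\theta]\wedge1)\Delta\,t .\]
This set is compact, and restriction maps $T_{i+1}$ into $T_i$. By
\cite[Theorem 5.1]{R1}, $BS_i\to B\F_i$ has a retractive transfer. Its composite with
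$\Sp[BS_i]\to\Sp[BS]$ lies in $T_i$. Hence $\lim T_i$ is nonempty. Since the $\lim^1$
terms vanish, an element of this limit is a retractive transfer for $\Sp[\theta]$.
\end{proof}

\section{Applications}\label{sec:appl}

Theorem \ref{thm:main} reduces the construction of a $p$-local compact group to the
construction of a transfer. We give three instances.

\subsection{Retracts and fibrations}
Transitivity of domination and Lemma \ref{lem:examples} give the following.

\begin{corollary}\label{cor:closure}
Let $Y$ be a $p$-good space whose completion is the classifying space of a $p$-local
compact group. A connected space $X$ has the same property in each of these cases.
\begin{itemize}
\item[(a)] $X$ is a homotopy retract of $Y$.
\item[(b)] There is a fibration $F\to Y\to X$ with $H^*F$ finite and $\chi(F)$ prime
to $p$.
\end{itemize}
\end{corollary}

The $p$-normalizer of a maximal torus in a $p$-compact group has index of Euler
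characteristic prime to $p$ \cite{DW}. So (b) contains the theorem of \cite{BLO3} that
$p$-compact groups are $p$-local compact groups. Applied next to the cover belonging to
a Sylow subgroup of the group of components, it gives the theorem of \cite{BLO4} on
finite loop spaces.

\subsection{Stable rigidity}

\begin{theorem}
Let $\F$ be a saturated fusion system over a discrete $p$-toral group $S$, and let $X$
be any space. If there is an equivalence $\Sp[B\F]\simeq\Sp[X]$ that is a coalgebra map,
then $X\pc\simeq B\F$. In particular this applies to $B\F=BK\pc$ for every finite group
or compact Lie group $K$.
\end{theorem}
\begin{proof}
The space $X$ is connected. By Proposition \ref{prop:converse}, the composite
$\Sp[BS]\to\Sp[B\F]\simeq\Sp[X]$ has a retractive transfer. By Theorem \ref{thm:desusp} it
is induced by a map $f\colon BS\to X$.

Apply that theorem to both $X$ and $B\F$. It shows that, for $\psi,\psi'\colon P\to S$, we
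have $fB\psi\simeq fB\psi'$ if and only if $\theta B\psi\simeq\theta B\psi'$. By (F1), $f$ has
no nontrivial null subgroup and its fusion system is $\F$. Now use Proposition
\ref{prop:type}.
\end{proof}

\subsection{Twisted fixed points of $p$-compact groups}
Let $BG$ be a connected $p$-compact group, with maximal torus $BT$, Weyl group $W$ and
lattice $L=\pi_2BT$. A self-equivalence $\sigma$ of $BG$ determines a coset
$W\sigma_L\subseteq GL(L)$. Call $\sigma$ a \emph{Steinberg automorphism} if no element of
this coset has the eigenvalue $1$. An example is $\sigma=\tau\psi^q$, where $\tau$ has finite
order and $\psi^q$ is the unstable Adams operation of a unit $q\in\Z_p^\times$ of infinite
order. For a self-map $a$ of a space $Y$, write $Y^{ha}$ for the homotopy equalizer of $a$
and the identity.

\begin{theorem}
If $\sigma$ is a Steinberg automorphism of a connected $p$-compact group $BG$, then
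$BG^{h\sigma}$ is the classifying space of a $p$-local finite group.
\end{theorem}
\begin{proof}
The space $E=BG^{h\sigma}$ is connected and $p$-complete, since $BG$ is simply connected and
$p$-complete. Let $BN\to BG$ be the normalizer of the maximal torus \cite{DW}. It is natural
for equivalences, so $\sigma$ lifts to $BN$, and we get a map $E_N=BN^{h\sigma}\to E$.

The fibres of $E_N\to BW^{h\sigma}$ are the spaces $BT^{hw\sigma_L}$. By hypothesis these are
the classifying spaces of the finite groups $L/(w\sigma_L-1)L$. So $E_N$ is a finite disjoint
union of classifying spaces of finite groups $\Gamma_i$.

Let $F=G/N$ be the fibre of $BN\to BG$. Its fundamental group is $W$ and its universal cover
is $G/T$. We use three facts from \cite{DW}: the space $G/T$ has finite cohomology; so does its
homotopy quotient by a Sylow $p$-subgroup $W_p\le W$; and $H^*(G/T;\Z_p)\otimes\Q$ is the regular
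representation of $W$. By the third, $H^*(F;\Z_p)\otimes\Q=\Q_p$. By the first two,
$C_*(G/T;\Z_p)$ is a perfect complex over the local ring $\Z_pW_p$, and hence over $\Z_pW$. The
ring spectrum $\Sp[\Omega F]$ is connective with $\pi_0=\Z_pW$, and $C_*(G/T;\Z_p)$ is the base
change of the module $\Sp$ to $\pi_0$. It follows that $\Sp$ is a perfect
$\Sp[\Omega F]$-module.

A self-equivalence $a$ of $F$ therefore has a Reidemeister trace $\Sp\to\Sp[F^{ha}]$. This is the
bicategorical trace of $a$ on that perfect module. It is coherently natural in the pair $(F,a)$,
and its degree is the Lefschetz number of $a$ \cite{PS,CCRY}. Here the Lefschetz number is $1$,
because $F$ is rationally acyclic.

Each point of $E$ determines a self-equivalence $a$ of a fibre $F$ of $BN\to BG$, and the fibre of
$E_N\to E$ over that point is $F^{ha}$. As in Lemma \ref{lem:examples}(c), the Reidemeister traces
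assemble to a map
\[t\colon\Sp[E]\longrightarrow\Sp[E_N]=\bigvee_i\Sp[B\Gamma_i]\]
of degree one that satisfies Frobenius reciprocity. Each component of $t$ also satisfies Frobenius
reciprocity, and at least one has unit degree. By Lemma \ref{lem:examples}, $E$ is dominated by some
$B\Gamma_i$, and so by the classifying space of a Sylow $p$-subgroup of $\Gamma_i$. Theorem
\ref{thm:main} now gives $E\simeq B\F$, where $\F$ is a saturated fusion system over a quotient of
this finite $p$-group.
\end{proof}

\end{document}
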